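\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\der}{\mathrm{der}}
\newcommand{\scon}{\mathrm{sc}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\fp}{\mathfrak{p}}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{remark}[thm]{Remark}

\begin{document}

\title{Homotheties in Galois Actions on \'Etale Cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}
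\maketitle

\section{Introduction}

Let $K\subset\bar\Q\subset\C$ be a number field with absolute Galois group $\Gal_K$, and let $X$ be a smooth projective variety over $K$. For each prime $\ell$, let $V_\ell^i$ be the semisimplification of the Galois module $H^i(\bar X,\Q_\ell)$, and put $V_\ell:=\bigoplus_i V_\ell^i$. We write $\rho_\ell$ for the representation of $\Gal_K$ on $V_\ell$, $\Gamma_\ell$ for its image, and $\bG_\ell$ for the Zariski closure of $\Gamma_\ell$. The \emph{weight cocharacter}
$$w\colon \Gm\to\GL(V_\ell)$$
is defined by letting $w(a)$ act on $V_\ell^i$ as the homothety $a^i$. Serre's conjectures on maximal motives \cite[\S11]{Serre94} predict that
\begin{equation}
\label{conj}
w(\Z_\ell^\times)\subset\Gamma_\ell
\end{equation}
for all but finitely many $\ell$.

When $X$ is an abelian variety, this is a conjecture of Lang \cite{Lang}. In that case Bogomolov \cite{Bog} proved that $\Gamma_\ell\cap w(\Z_\ell^\times)$ has finite index in $w(\Z_\ell^\times)$, and Serre \cite{Serre86} proved that the index is bounded as $\ell$ varies. By work of Zywina \cite{Zywina}, it is bounded in terms of $\dim X$ once $\ell$ is large. Wintenberger \cite{Win} proved Lang's conjecture in dimension at most $4$ and deduced it in general from the Mumford--Tate conjecture. See \cite{BP} for a recent account, and for the situation in positive characteristic.

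For arbitrary $X$, the semisimple part of $\Gamma_\ell$ is known to be as large as possible for a set of primes of density $1$ \cite{Larsen}, and for all large $\ell$ in type A \cite{HL}. Moreover, Hui \cite{Hui2,Hui3} has shown that the (mod $\ell$) image is the group of points of a reductive group, up to an index which depends on $X$. Results of this kind cannot decide (\ref{conj}). For example, let $\ell\equiv1\pmod m$, and consider the pairs $(g,a)\in\PGL_m(\F_\ell)\times\F_\ell^\times$ for which $a\det g$ is an $m$th power. They form a subgroup of index $m$ which contains the image of $\SL_m(\F_\ell)$ but meets $\F_\ell^\times$ only in the $m$th powers. The problem is to exclude relations of this sort.

We prove the following.

\begin{thm}
\label{main}
Let $X$ be any smooth projective variety over a number field.
\begin{enumerate}
\item[(i)] The primes $\ell$ such that $w(\Z_\ell^\times)\subset\Gamma_\ell$ have natural density $1$.
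\item[(ii)] For all sufficiently large $\ell$ and all $a\in\Z_\ell^\times$, we have $w(a)^{60}\in\Gamma_\ell$.
\item[(iii)] Suppose that, for one prime $\ell_0$, every simple factor of $\bG_{\ell_0}^\circ$ over $\bar\Q_{\ell_0}$ is of type $A_m$ with $m\notin\{1,2,3,7,8\}$, and at most one is of type $A_4$. Then $w(\Z_\ell^\times)\subset\Gamma_\ell$ for all sufficiently large $\ell$.
\end{enumerate}
\end{thm}

No form of the Mumford--Tate conjecture is assumed. The theorem stops short of the full conjecture: for general $X$ it leaves open a set of primes of density $0$, at almost all of which the index divides $60$.

The proof rests on an identity for Weil numbers (Lemma~\ref{weil}). A suitable commutator with complex conjugation multiplies every $N$th root of a Weil number of weight $i$ by $\zeta^i$, where $\zeta$ is a primitive $N$th root of unity. Thus $w$ appears in the Kummer theory of each Frobenius element. To pass from Frobenius elements to $\Gamma_\ell$ we argue in two ways. For (i), we fix finitely many Frobenius elements and vary $\ell$, a method which goes back to \cite{LP,Larsen}. For (ii) and (iii), we prove a reciprocity law for a quotient of the Kummer class, which allows us to fix $\ell$ and vary the Frobenius element. Kummer theory was used by Khare \cite{Khare} to prove reciprocity laws for abelian compatible systems. For (iii) we also use, as in \cite{Hui1,HL}, the absence of proper subsystems of full rank in type A.

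\section{The Main Theorem}

We begin with two elementary lemmas. The first is a variant of an argument of Borel and de Siebenthal, and it accounts for the number $60$.

\begin{lem}
\label{roots}
Let $R$ be a root system, not necessarily reduced, and let $\Phi\subset R$ be a reduced root system of the same rank.
\begin{enumerate}
\item[(i)] The group $\Z R/\Z\Phi$ is killed by $60$. It is killed by $2$ if $R$ has no component of exceptional type, and it is trivial if all components of $R$ are of type A.
\item[(ii)] If every component of $\Phi$ is of type $A_m$ with $m\notin\{1,2,3,7,8\}$, and at most one is of type $A_4$, then $R=\Phi$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $B$ be a base of $\Phi$ and let $\gamma\in R$. The Weyl group of $\Phi$ preserves $R$ and $\Phi$ and acts trivially on $\Z R/\Z\Phi$, so we may assume $(\gamma,b)\le0$ for all $b\in B$. The Cartan integers of $B\cup\{\gamma\}$ then form a generalized Cartan matrix. The Gram matrix of this set is positive semidefinite, and $B$ is a basis, so the connected component of the diagram which contains $\gamma$ is affine. Its labels are the coefficients of a linear relation between $\gamma$ and $B$. Hence the order of $\gamma$ modulo $\Z\Phi$ divides a label of an affine diagram.

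We now consult the list of affine diagrams \cite[\S4.8]{Kac}. All labels are at most $6$. A diagram with a label greater than $2$ contains $E_6$, $F_4$, or $G_2$. A diagram with a label greater than $1$ contains $D_4$ or joins two roots of different lengths. This gives (i).

If one vertex is removed from an affine diagram which is not of the form $A_m^{(1)}$, what remains has a component not of type A, or has a component $A_m$ with $m\in\{1,2,3,7,8\}$, or is $A_4\times A_4$. So in case (ii) our diagram is $A_m^{(1)}$, and $-\gamma$ is the highest root of a component of $\Phi$.
\end{proof}

Let $c\in\Gal_\Q$ denote complex conjugation.

\begin{lem}
\label{weil}
Let $p$ be a prime, $N$ a positive integer, and $r$ the positive $N$th root of $p$. Let $\tau\in\Gal_\Q$, and put
$$\zeta:=\tau(r)/r,\qquad h:=\tau c\tau^{-1}c.$$
If $i\in\Z$ and all conjugates of $y\in\bar\Q$ have absolute value $r^{i/2}$, then $h(y)=\zeta^iy$.
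\end{lem}

\begin{proof}
Put $c':=\tau c\tau^{-1}$. We have $c(y)=r^i/y$, and the same holds for $\tau^{-1}(y)$, so $c'(y)=\zeta^ir^i/y$. In particular, $c'(r)=\zeta^2r$. Therefore
$$h(y)=\frac{c'(r)^i}{c'(y)}=\frac{\zeta^{2i}r^iy}{\zeta^ir^i}=\zeta^iy.\qedhere$$
\end{proof}

It suffices to prove Theorem~\ref{main} after replacing $K$ by a finite extension, or after adding further summands to the graded representation $V_\ell$. We use both possibilities. The device of adding an abelian system is borrowed from \cite{Hui1}.

By \cite[6.14]{LP}, we may assume that every $\bG_\ell$ is connected. Choose finitely many algebraic Hecke characters of $K$ whose infinity types generate a subgroup of finite index in the group of all infinity types. Their sum, with scalars restricted to $\Q$, is a semisimple abelian compatible system $\{\beta_\ell\}$. It is graded by the weights of the characters, which are integers. Let $n_0:=\dim V_\ell$, and replace
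$$\rho_\ell\quad\text{by}\quad\rho_\ell\oplus\beta_\ell^{\oplus(n_0+1)}.$$
From now on $\Gamma_\ell$, $\bG_\ell$, and $w$ refer to the enlarged system, $n$ is its dimension, and $\beta_\ell$ is regarded as a representation of $\bG_\ell$. The derived group $\bG_\ell^{\der}$ of $\bG_\ell^\circ$ has not changed.

\begin{lem}
\label{abelian}
The following statements hold over $K$ and over any fixed finite extension of $K$.
\begin{enumerate}
\item[(i)] The identity component of the kernel of $\beta_\ell$ on $\bG_\ell$ is $\bG_\ell^{\der}$.
\item[(ii)] For large $\ell$, the group $\beta_\ell(\Gamma_\ell)$ contains the homotheties by which $w(1+\ell\Z_\ell)$ acts on the space of $\beta_\ell$.
\end{enumerate}
\end{lem}

\begin{proof}
A character $\chi$ of the original monodromy group over $\bar\Q_\ell$ gives a Hodge--Tate character of $\Gal_K$. This comes from an algebraic Hecke character \cite[Chap.~III]{ALR}, so a power of $\chi$ is a product of powers of constituents of $\beta_\ell$. Thus $(\ker\beta_\ell)^\circ$ is a subgroup of the original group on which all characters vanish, and it lies in the derived group. The opposite inclusion is clear.

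For (ii), let $d$ be the degree of the field on which the Hecke characters were chosen, and let $\ell$ be prime to their conductors. The exponents in the infinity type of a character of weight $i$ add up to $di/2$. Hence, for $a\in\Z_\ell^\times$, the id\`ele which is $a^{2}$ at all places above $\ell$ and $1$ elsewhere acts through $\beta_\ell$ as $w(a)^{\pm d}$, the sign depending only on the normalization of class field theory. Finally, $1+\ell\Z_\ell$ is divisible by any fixed positive integer when $\ell$ is large.
\end{proof}

Let $\bar\rho_\ell$ be the semisimplified reduction of $\rho_\ell$, and let $\bar\Gamma_\ell\subset\GL_n(\F_\ell)$ be its image. The reduction inherits the grading and the cocharacter $w$. The kernel $\Delta_\ell$ of $\Gamma_\ell\to\bar\Gamma_\ell$ is a pro-$\ell$ group. We need the following result of Hui \cite[Theorem~3.19]{Hui1}, \cite[Theorems~2.11 and 3.1]{Hui3}; see also \cite[Theorems~2.1 and 2.2]{DH}.

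\begin{thm}[Hui]
\label{envelope}
Let $\{\rho_\ell\colon\Gal_K\to\GL_n(\Q_\ell)\}$ be a semisimple compatible system. Assume that for large $\ell$:
\begin{enumerate}
\item[(a)] after a fixed Tate twist, the tame inertia weights of $\bar\rho_\ell$ at the places above $\ell$ lie in a fixed finite interval;
\item[(b)] over a fixed finite extension of $K$, the inertia groups at all places not above $\ell$ act unipotently in $\bar\rho_\ell$.
\end{enumerate}
Then, after replacing $K$ by a finite extension, every $\bG_\ell$ is connected, and for large $\ell$ there are connected reductive groups $\bH_\ell\subset\GL_{n,\F_\ell}$ with the following properties.
\begin{enumerate}
\item[(i)] $\bar\Gamma_\ell$ is a subgroup of $\bH_\ell(\F_\ell)$ of index at most a constant $C$.
\item[(ii)] There are split tori $\bT_0^{\der}\subset\bT_0\subset\Gm^n$ over $\Z$ such that, if $\bG$ is any of the groups $\bG_\ell$ or $\bH_\ell$ and $\bT$ is a maximal torus of $\bG$, the pair $\bT\cap\bG^{\der}\subset\bT$ is conjugate in $\GL_n$ over the algebraic closure to $\bT_0^{\der}\subset\bT_0$.
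\end{enumerate}
\end{thm}

Conditions (a) and (b) hold for the cohomology of smooth projective varieties (see \cite[\S2.3]{DH}), and they hold for $\beta_\ell$ by class field theory. So we may assume that the conclusions hold over $K$. We take $C\ge3$ and fix
$$N:=C!.$$
Then $g^N\in\bar\Gamma_\ell$ for all $g\in\bH_\ell(\F_\ell)$. In particular, if $\ell>C$, then $\bar\Gamma_\ell$ contains all unipotent elements of $\bH_\ell(\F_\ell)$. Let $\bH_\ell^{\scon}$ be the simply connected cover of $\bH_\ell^{\der}$. The group $\bH_\ell^{\scon}(\F_\ell)$ is generated by unipotent elements \cite[12.4]{Steinberg}, so its image lies in $\bar\Gamma_\ell$. This image is perfect and has index prime to $\ell$. It follows that every abelian quotient of $\bar\Gamma_\ell$ has order prime to $\ell$.

Let $\Lambda^{\der}\subset\Lambda\subset\Z^n$ be the cocharacter lattices of $\bT_0^{\der}\subset\bT_0$, and let $\Pi\subset S_n$ be the stabilizer of $\Lambda$. A \emph{frame} of a torus $\bT$ as in Theorem~\ref{envelope}(ii) is an ordering of its $n$ weights which identifies it with $\bT_0$. Any two frames differ by an element of $\Pi$. The weights of $\beta_\ell$ are exactly the weights of multiplicity greater than $n_0$, and by Lemma~\ref{abelian}(i) their common kernel on $\Lambda$ is $\Lambda^{\der}$. Hence $\Pi$ preserves $\Lambda^{\der}$, and in \emph{every} frame the coroots of $\bG_\ell$ or $\bH_\ell$ span $\Lambda^{\der}\otimes\Q$.

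Next we recall Serre's Frobenius tori, in the form used in \cite{LP}. Let $k$ be a perfect field. We call $x\in\bT_0(\bar k)$ \emph{generic} if
\begin{itemize}
\item coordinates which are distinct as characters of $\bT_0$ take distinct values at $x$, and
\item $s(x)\notin\bT_0$ for all $s\in S_n\setminus\Pi$.
\end{itemize}
The other points lie in the kernels of finitely many non-trivial characters of $\bT_0$, which do not depend on $k$. A monic polynomial $f\in k[t]$ of degree $n$ is generic if some ordering $x$ of its roots is a generic point, and a matrix is generic if its characteristic polynomial is. In that case, the functions $x_j\mapsto y_j$ on the set of roots, for $y\in\bT_0(\bar k)$, form a torus $\bT_f$. It does not depend on the ordering chosen, so it is defined over $k$. The identity function on the roots is a $k$-point of $\bT_f$.

Suppose that $g$ is a generic rational point of $\bG=\bG_\ell$ or $\bH_\ell$, with characteristic polynomial $f$, and let $\bT$ be a maximal torus containing the semisimple part of $g$. The eigenspaces of this semisimple part are the weight spaces of $\bT$, so its centralizer in $\bG$ is $\bT$. Hence $g$ is semisimple, $\bT$ is the only maximal torus containing $g$, and there is a canonical isomorphism $\bT\cong\bT_f$ taking $g$ to the identity function. If $g\in\Gamma_\ell$ has generic image $\bar g\in\bar\Gamma_\ell$, then $g$ is generic, and its distinct eigenvalues remain distinct (mod $\ell$). The construction of $\bT_f$ can then be carried out over $\Z_\ell$. It gives a torus over $\Z_\ell$ which has $g$ as an integral point and whose special fiber is the maximal torus of $\bH_\ell$ containing $\bar g$.

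\begin{lem}
\label{count}
The proportion of non-generic elements is $O(1/\ell)$ in $\bar\Gamma_\ell$, and also in $\bar\Gamma_\ell\cap\bT(\F_\ell)$ for each maximal $\F_\ell$-torus $\bT$ of $\bH_\ell$.
\end{lem}

\begin{proof}
Let $d:=\dim\bT_0$. A point of $\bT(\F_\ell)$ which is killed by a character is killed by the Galois conjugates of that character. So the non-generic points lie in a bounded number of $\F_\ell$-subgroups of dimension less than $d$, each with a bounded number of components. There are therefore $O(\ell^{d-1})$ of them, while $|\bT(\F_\ell)|\ge(\ell-1)^d$. The group $\bH_\ell$ has $\ell^{\dim\bH_\ell-d}$ maximal $\F_\ell$-tori \cite[14.16]{Steinberg}, no two of which share a generic element, and it has at most $(\ell+1)^{\dim\bH_\ell}$ rational points. This proves the estimate for $\bT(\F_\ell)$ and $\bH_\ell(\F_\ell)$, and hence for their subgroups of index at most $C$.
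\end{proof}

Let $v$ be a prime of $K$ of degree $1$ outside the exceptional set of the system, and let $p$ be its residue characteristic. Let $f_v\in\Q[t]$ be the characteristic polynomial of the geometric Frobenius $\Fr_v$. We say that $v$ is \emph{generic} if $f_v$ is generic, and \emph{generic at} $\ell\ne p$ if $\bar\rho_\ell(\Fr_v)$ is generic. By Lemma~\ref{count} and the Chebotarev density theorem, the primes which are not generic at $\ell$ have density $O(1/\ell)$. Consequently the generic primes have density $1$. A generic prime is generic at all but finitely many $\ell$.

For generic $v$, let $\bT_v:=\bT_{f_v}$, and let $F_v\in\bT_v(\Q)$ be its distinguished point. For every $\ell\neq p$, we can identify $\bT_v\times\Q_\ell$ with a maximal torus of $\bG_\ell$ and $F_v$ with $\rho_\ell(\Fr_v)$. By Deligne's theorem \cite{Deligne}, all conjugates of an eigenvalue on the graded piece of degree $i$ have absolute value $p^{i/2}$. Taking absolute values, we see that any character of $\Gm^n$ which vanishes at the tuple of eigenvalues vanishes on $w$. Thus $w$ is a cocharacter of $\bT_v$, defined over $\Q$. In particular, $w$ is a central cocharacter of $\bG_\ell$, and of $\bH_\ell$ for large $\ell$.

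If $\tau$, $\zeta$, and $h$ are as in Lemma~\ref{weil}, then $h$ fixes the roots of $f_v$, and the lemma gives
\begin{equation}
\label{key}
h(x)=x\,w(\zeta)\qquad\text{for all $x\in\bT_v(\bar\Q)$ with $x^N=F_v$.}
\end{equation}

The next proposition reduces Theorem~\ref{main} to a statement (mod $\ell$).

\begin{prop}
\label{lift}
If $\ell$ is sufficiently large, $a\in\Z_\ell^\times$, and $w(\bar a)\in\bar\Gamma_\ell$, then $w(a)\in\Gamma_\ell$.
\end{prop}

\begin{proof}
Write $a=a_0u$, where $a_0^{\ell-1}=1$ and $u\in1+\ell\Z_\ell$. Lift $w(\bar a)$ to $g\in\Gamma_\ell$ of finite order prime to $\ell$. Then $gw(a_0)^{-1}$ has order prime to $\ell$ and unipotent reduction, so $g=w(a_0)$. It remains to show that $w(u)\in\Gamma_\ell$.

We claim that $\bH_\ell$ has a maximal $\F_\ell$-torus $\bar\bT$ such that the group $W$ of rational elements of its Weyl group fixes no non-zero vector of $\Lambda^{\der}$. It is enough to check this for an absolutely simple group over a finite field. If $-1$ belongs to the Weyl group, any torus will do. Otherwise, the type is $A_m$, $D_{2m+1}$, or $E_6$, and every automorphism of the root system is a Weyl element up to sign. We can then choose a torus on whose roots the Galois group acts by $\pm1$, and all Weyl elements are rational.

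Let $\bar Q$ be the normalizer of $\bar\bT$ in $\bar\Gamma_\ell$. Its order is prime to $\ell$. Since $\bar\Gamma_\ell$ contains the image of $\bH_\ell^{\scon}(\F_\ell)$, Lang's theorem shows that $\bar Q$ maps onto $W$. By the Schur--Zassenhaus theorem, $\bar Q$ lifts isomorphically to a subgroup $Q\subset\Gamma_\ell$. By Lemma~\ref{count}, there is a generic $\bar t\in\bar Q\cap\bar\bT(\F_\ell)$. Its lift $t\in Q$ lies in a unique maximal torus $\bT$ of $\bG_\ell$, which is the centralizer of $t$. For $q\in Q$, the generic element $qtq^{-1}$ commutes with $t$, so $q$ normalizes $\bT$. The projections onto the eigenspaces of $t$ lie in $\bar\Z_\ell[t]$ and reduce to those of $\bar t$. Hence $q$ permutes the eigenspaces of $t$ as its reduction permutes those of $\bar t$. In other words, $Q$ acts on the cocharacter lattice $\Lambda$ of $\bT$ through $W$.

The group $\beta_\ell(\Gamma_\ell)/\beta_\ell(\Delta_\ell)$ is an abelian quotient of $\bar\Gamma_\ell$, so its order is prime to $\ell$. By Lemma~\ref{abelian}(ii), it follows that $\beta_\ell(w(u))\in\beta_\ell(\Delta_\ell)$. Now $t$ has order prime to $\ell$, acts by conjugation on the pro-$\ell$ group $\Delta_\ell$, and acts trivially on its quotient $\beta_\ell(\Delta_\ell)$. Therefore the centralizer of $t$ in $\Delta_\ell$ maps onto $\beta_\ell(\Delta_\ell)$. We obtain $x\in\Delta_\ell\cap\bT(\Q_\ell)$ such that $y:=xw(u)^{-1}$ lies in $\ker\beta_\ell$.

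The number of components of $\bT\cap\ker\beta_\ell$ does not depend on $\ell$, and $y$ generates a pro-$\ell$ group. So for large $\ell$, the element $y$ lies in the identity component, whose cocharacter lattice is $\Lambda^{\der}$. As $\sum_{s\in W}s$ kills $\Lambda^{\der}$, we have $\prod_{s\in W}s(y)=1$, and
$$w(u)^{|W|}=\prod_{s\in W}s(x)\in\Gamma_\ell.$$
Since $|W|$ is prime to $\ell$, this implies $w(u)\in\Gamma_\ell$.
\end{proof}

We now treat the case of density $1$.

\begin{prop}
\label{density}
The primes $\ell$ such that $w(\F_\ell^\times)\subset\bar\Gamma_\ell$ have natural density $1$.
\end{prop}

\begin{proof}
For generic $v$, let $E_v$ be the field generated by all $N$th roots of the roots of $f_v$. It is Galois over $\Q$, contains $\mu_N$, and has degree at most $D:=n!\,N^{n+1}$. Let $\Omega_v$ be the set of $\sigma\in\Gal_\Q$ for which there exist $x\in\bT_v(\bar\Q)$ and a primitive $N$th root of unity $\zeta$ with
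$$x^N=F_v,\qquad \sigma(x)=x\,w(\zeta).$$
This set is stable under conjugation and is a union of cosets of $\Gal_{E_v}$.

Suppose that $\ell$ is large, $v$ is generic at $\ell$, and an arithmetic Frobenius element at $\ell$ belongs to $\Omega_v$. Reduce the corresponding $x$ and $\zeta$ to $\bar x$ and $\bar\zeta$, and choose $b\in\bar\F_\ell^\times$ with $b^{\ell-1}=\bar\zeta$. Then $z:=\bar x\,w(b)^{-1}$ is an $\F_\ell$-point of the maximal torus of $\bH_\ell$ containing $\bar\rho_\ell(\Fr_v)$, so
$$w(b^N)=\bar\rho_\ell(\Fr_v)\,z^{-N}\in\bar\Gamma_\ell.$$
If $a\in\F_\ell^\times$ and $b_1^N=a$, then $b_1^{\ell-1}=\bar\zeta^j$ for some $j$. Thus $b_1=b^ja_1$ with $a_1\in\F_\ell^\times$, and
$$w(a)=w(b^N)^j\,w(a_1)^N\in\bar\Gamma_\ell.$$
By the Chebotarev density theorem, it therefore suffices to show that finite unions of the sets $\Omega_v$ have Haar measure arbitrarily close to $1$.

We claim that for each finite Galois extension $E/\Q$ there is a generic $v$ such that $\Omega_v$ maps onto $\Gal(E/\Q)$. Choose primes $\ell_1,\ldots,\ell_m$, prime to $N$ and unramified in $E$, whose Frobenius classes cover $\Gal(E/\Q)$. Choose a generic $v$, of residue characteristic $p$ unramified in $E$ and distinct from the $\ell_j$, such that $\bar\rho_{\ell_j}(\Fr_v)=1$ for all $j$. Then $F_v$ generates a pro-$\ell_j$ subgroup of $\bT_v(\Q_{\ell_j})$, so it has an $N$th root which is fixed by a decomposition group at $\ell_j$. Consequently, each element of $\Gal(E/\Q)$ has a lift $\sigma\in\Gal_\Q$ which fixes some $N$th root $x$ of $F_v$. By Eisenstein's criterion, $t^N-p$ is irreducible over $E$. So there exists $\tau\in\Gal_E$ for which $\zeta=\tau(p^{1/N})/p^{1/N}$ is primitive. The commutator $h=\tau c\tau^{-1}c$ lies in $\Gal_E$, and (\ref{key}) gives $h\sigma(x)=x\,w(\zeta)$. Thus $h\sigma\in\Omega_v$, which proves the claim.

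Choose $v_1,v_2,\ldots$ successively, obtaining $v_{k+1}$ from the claim applied to $E=E_{v_1}\cdots E_{v_k}$. The complement of $\Omega_{v_1}\cup\cdots\cup\Omega_{v_k}$ is a union of cosets of $\Gal_E$, and $\Omega_{v_{k+1}}$ occupies a fraction at least $1/D$ of each such coset. By induction, this complement has measure at most $(1-1/D)^k$.
\end{proof}

To reach all large $\ell$, we pass to a quotient of the Kummer class of $F_v$ whose ramification can be controlled. Let $R\subset\Lambda$ be the set of all coroots of all the groups $\bG_\ell$ and $\bH_\ell$, taken in all frames. It is stable under $\Pi$. The reflection attached to $\gamma\in R$ comes from $\Pi$ and moves each element of $\Lambda$ by an integer multiple of $\gamma$. Also, $\gamma$ is a primitive vector or twice a primitive vector. Hence $R$ is finite, and it is a root system in $\Lambda^{\der}\otimes\Q$, possibly non-reduced. The coroots of each $\bG_\ell$ and each $\bH_\ell$ form a subsystem of full rank.

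Put
$$\Lambda':=\Z R+N\Lambda.$$
This lattice is stable under $\Pi$. So each torus $\bT$ considered above, over a field $k$ of characteristic prime to $N$, has an isogeny $\bT'\to\bT$ over $k$ such that $\bT'$ has cocharacter lattice $\Lambda'$. The $N$th power map of $\bT$ factors through $\bT'$. The kernel of the isogeny is the quotient $(\Lambda/\Lambda')\otimes\mu_N$ of $\bT[N]=\Lambda\otimes\mu_N$. For generic $v$, let $M_v$ be the kernel of $\bT_v'\to\bT_v$, and let
$$\delta_v\in H^1(\Q,M_v)$$
be the coboundary of $F_v$. It is represented by the image in $M_v$ of the cocycle $\sigma\mapsto\sigma(x)/x$, where $x^N=F_v$.

\begin{lem}
\label{unramified}
The splitting field of the Galois module $M_v$ does not depend on $v$. There is a finite set of primes $S$, independent of $v$, such that $\delta_v$ is unramified outside $S\cup\{p\}$.
\end{lem}

\begin{proof}
As $\Lambda'$ contains the coroots of $\bG_\ell$, it defines a central isogeny $\bG'_\ell\to\bG_\ell$ over $\Q_\ell$. Let $Z_\ell$ be its kernel. The inverse image of a maximal torus $\bT$ is $\bT'$. So for $\ell\ne p$, the restriction of $M_v$ to $\Q_\ell$ is isomorphic to $Z_\ell$. The splitting fields attached to two generic primes therefore have the same completely split primes, with finitely many exceptions, and they coincide.

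The coboundary map $\partial\colon\bG_\ell(\Q_\ell)\to H^1(\Q_\ell,Z_\ell)$ is a homomorphism, and the restriction of $\delta_v$ to $\Q_\ell$ is $\partial(\rho_\ell(\Fr_v))$. It suffices to show that $\partial(\Gamma_\ell)$ consists of unramified classes when $\ell$ is large. The target is killed by $N$, so $\partial$ kills $\Delta_\ell$ and induces a homomorphism on $\bar\Gamma_\ell$. If $g\in\Gamma_\ell$ has generic reduction, it is an integral point of a torus $\bT$ over $\Z_\ell$. As $\bT'\to\bT$ is finite \'etale over $\Z_\ell$, the class $\partial(g)$ is unramified. By Lemma~\ref{count}, more than half the elements of $\bar\Gamma_\ell$ are generic, so these elements generate $\bar\Gamma_\ell$.
\end{proof}

\begin{prop}
\label{large}
Let $e$ be a positive integer such that $e\Z R\subset\Z\Phi$ for every reduced subsystem $\Phi\subset R$ of full rank. Then $w(\F_\ell^\times)^e\subset\bar\Gamma_\ell$ for all sufficiently large $\ell$.
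\end{prop}

\begin{proof}
We first observe that if $\bT$ is a maximal $\F_\ell$-torus of $\bH_\ell$, then
\begin{equation}
\label{power}
z^e\in\bar\Gamma_\ell\quad\text{for every $z$ in the image of $\bT'(\F_\ell)\to\bT(\F_\ell)$.}
\end{equation}
Indeed, let $\Phi$ be the set of coroots of $\bH_\ell$, and let $\bT''\to\bT$ be the isogeny with cocharacter lattice $\Z\Phi+N\Lambda$. This lattice contains $e\Lambda'$, so $z^e$ lifts to $\bT''(\F_\ell)$. Let $\bT^{\scon}$ be the maximal torus of $\bH_\ell^{\scon}$ above $\bT$. The homomorphism $\bT^{\scon}\times\bT\to\bT''$ given on cocharacters by $(\lambda,\mu)\mapsto\lambda+N\mu$ is surjective on cocharacters. Its kernel is thus a torus, and it is surjective on $\F_\ell$-points by Lang's theorem. So $z^e$ is the product of an element coming from $\bH_\ell^{\scon}(\F_\ell)$ and an $N$th power. Both lie in $\bar\Gamma_\ell$.

Next we select a set of Frobenius elements. Let $L$ be a finite Galois extension of $\Q$ containing $K$, $\mu_N$, and the splitting field of the modules $M_v$. Enlarge the set $S$ of Lemma~\ref{unramified} so that it contains the primes dividing $N$ and those ramified in $L$. Up to isomorphism there are only finitely many modules $M_v$. For each of them, only finitely many classes in $H^1(\Q,M_v)$ are unramified outside $S$. So there is a finite set of primes $S'$, disjoint from $S$, with the following property:
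\begin{quote}
any of these classes which is locally trivial at all primes in $S'$ is locally trivial at all primes outside $S$.
\end{quote}
By a theorem of Chevalley \cite{Chevalley}, there is an integer $m$ such that every unit of $L$ congruent to $1$ (mod $m$) is an $N$th power. We take $m$ to be divisible by all primes in $S\cup S'$.

Let $\Sigma_0$ be the set of primes $\fp\nmid m$ of $L$ such that
\begin{itemize}
\item $\fp$ has degree $1$, and $\fp=(\pi)$ for some $\pi\equiv1\pmod m$;
\item the prime $v$ of $K$ below $\fp$ is generic, and $\bar\rho_{\ell}(\Fr_v)=1$ for all $\ell\in S'$.
\end{itemize}
Up to a set of density $0$, these are the primes which split in a certain finite Galois extension of $L$. So $\Sigma_0$ has positive density.

We now compute $\delta_v$ for $\fp=(\pi)\in\Sigma_0$. Let $\bS:=\Res_{L/\Q}\Gm$, and let $\kappa(\pi)\in H^1(\Q,\bS[N])$ be the Kummer class of $\pi\in\bS(\Q)$. The classes $\kappa(\pi)$ and $\delta_v$ restrict to homomorphisms on $\Gal_L$. Let $I\subset\Gal_L$ be an inertia group at $\fp$. Its maximal abelian quotient of exponent $N$ is cyclic of order $N$; let $\tau\in I$ map to a generator. Since $p$ splits completely in $L$, all conjugates of $\pi$ other than $\pi$ are units at $\fp$. Thus one coordinate of $\kappa(\pi)(\tau)$ is a primitive $N$th root of unity and the others are $1$. It follows that $\bS[N]$ is a free $(\Z/N)[\Gal(L/\Q)]$-module with basis $\kappa(\pi)(\tau)$. There is therefore a unique map of Galois modules
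$$\theta\colon\bS[N]\to M_v,\qquad\theta(\kappa(\pi)(\tau))=\delta_v(\tau).$$
The class $\delta_v-\theta_*\kappa(\pi)$ vanishes on $I$, so it is unramified at $p$. By Lemma~\ref{unramified}, it is unramified outside $S$. At each prime in $S'$, both $F_v$ and $\pi$ are local $N$th powers. By the choice of $S'$, we obtain the reciprocity law
\begin{equation}
\label{recip}
\delta_v=\theta_*\kappa(\pi)\quad\text{in $H^1(\Q_\ell,M_v)$ for every $\ell\notin S$.}
\end{equation}

Let $\bar w\colon\mu_N\to M_v$ be the map induced by $w$. The root of unity $\zeta=\tau(p^{1/N})/p^{1/N}$ is primitive, and (\ref{key}) gives
$$\bar w(\zeta)=\delta_v(\tau c\tau^{-1}c)=\delta_v(\tau)-c\cdot\delta_v(\tau).$$
Hence
\begin{equation}
\label{contains}
\bar w(\mu_N)\subset\theta(\bS[N]).
\end{equation}
There are only finitely many isomorphism classes of triples $(M_v,\theta,\bar w)$. So there is a subset $\Sigma\subset\Sigma_0$ of positive upper density on which the triple is isomorphic to a fixed one, $(M,\theta,\bar w)$.

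For $\ell\nmid m$, put
$$U_\ell:=(O_L/\ell)^\times/((O_L/\ell)^\times)^N\cong H^1(\F_\ell,\bS[N]).$$
This group has order at most $N^{[L:\Q]}$. Let $a$ be a generator of $\F_\ell^\times$, with Kummer class $(a)\in H^1(\F_\ell,\mu_N)$. The functor $H^1(\F_\ell,-)$ is right exact on finite modules. By (\ref{contains}), there is therefore an element $u_\ell\in U_\ell$ such that
$$\theta_*(u_\ell)=\bar w_*(a)\in H^1(\F_\ell,M).$$
Suppose that $\ell$ is large and that there exists $\fp=(\pi)\in\Sigma$, prime to $\ell$, such that $v$ is generic at $\ell$ and $\pi$ maps to $u_\ell$. Let $\bT$ be the maximal torus of $\bH_\ell$ containing $\bar\rho_\ell(\Fr_v)$. By (\ref{recip}), the points $w(a)$ and $\bar\rho_\ell(\Fr_v)$ of $\bT(\F_\ell)$ have the same coboundary in $H^1(\F_\ell,M)$. Their quotient therefore lifts to $\bT'(\F_\ell)$, and (\ref{power}) shows that $w(a)^e\in\bar\Gamma_\ell$.

Assume now that the proposition fails for infinitely many primes, and let $\ell_1,\ldots,\ell_k$ be distinct large primes for which it fails. For each $\fp=(\pi)\in\Sigma$ prime to all $\ell_j$, either $v$ is not generic at some $\ell_j$, or the image of $\pi$ in $U_{\ell_j}$ differs from $u_{\ell_j}$ for every $j$. By the choice of $m$, the rule $(\pi)\mapsto\pi$ is a well-defined homomorphism to $\prod_jU_{\ell_j}$ from the group of principal ideals prime to the $\ell_j$ with a generator $\pi\equiv1\pmod m$. It is surjective, and it depends only on the ray class (mod $m\ell_1\cdots\ell_k$). Primes are equidistributed in ray classes. So the upper density of $\Sigma$ is at most
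$$\bigl(1-N^{-[L:\Q]}\bigr)^k+O\Bigl(\sum_{j=1}^k\frac1{\ell_j}\Bigr),$$
where the implied constant is independent of $k$ and the $\ell_j$. Choosing first $k$ and then the $\ell_j$ sufficiently large, we can make this arbitrarily small. This contradicts the choice of $\Sigma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By Proposition~\ref{lift}, it suffices to prove the three statements for $\bar\Gamma_\ell$. Part (i) is Proposition~\ref{density}. By Lemma~\ref{roots}(i), Proposition~\ref{large} always applies with $e=60$, which gives (ii). In case (iii), Lemma~\ref{roots}(ii) shows that $R$ is the coroot system of $\bG_{\ell_0}$. All its components are of type A, so by Lemma~\ref{roots}(i), Proposition~\ref{large} applies with $e=1$.
\end{proof}

\section{Some Consequences and Variants}

\begin{cor}
\label{degree}
For a set of primes $\ell$ of density $1$, the image of $\Gal_K$ in $\GL(V_\ell^i)$ contains the $i$th power of every scalar in $\Z_\ell^\times$. In particular, Lang's conjecture holds for a set of primes of density $1$ for every abelian variety over a number field.
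\end{cor}

\begin{proof}
The first statement is Theorem~\ref{main}(i) projected to degree $i$. For an abelian variety, $H^1$ is dual to the rational Tate module, and it is semisimple by Faltings's theorem \cite{Faltings}.
\end{proof}

The exponent $i$ cannot be improved. If $X$ is the $i$th power of an elliptic curve $E$, with $i\ge1$, then $H^i(\bar X,\Q_\ell)$ contains $\operatorname{Sym}^iH^1(\bar E,\Q_\ell)$. A Galois element which acts as a scalar on the former must act as a scalar $a$ on $H^1(\bar E,\Q_\ell)$, so the first scalar is $a^i$.

\begin{cor}
\label{squares}
Suppose that, for one prime $\ell_0$, every simple factor of $\bG_{\ell_0}^\circ$ over $\bar\Q_{\ell_0}$ has rank at least $9$. Then $w(\Z_\ell^\times)^2\subset\Gamma_\ell$ for all sufficiently large $\ell$.
\end{cor}

\begin{proof}
Each component of $R$ contains the coroot system of a simple factor of $\bG_{\ell_0}^\circ$, so none is exceptional. By Lemma~\ref{roots}(i), we may take $e=2$ in Proposition~\ref{large}, and we conclude by Proposition~\ref{lift}.
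\end{proof}

Lang's conjecture is often stated adelically, and Theorem~\ref{main} can be put in that form.

\begin{cor}
\label{adelic}
There is an open subgroup $U\subset\hat\Z^\times$ such that the image of $\Gal_K$ in $\prod_\ell\GL(V_\ell)$ contains $w(U)^{60}$. Under the hypothesis of Theorem~\ref{main}(iii), $U$ can be chosen so that the image contains $w(U)$.
\end{cor}

\begin{proof}
By Serre's independence theorem \cite{Serre13}, after a finite extension of $K$ the image is $\prod_\ell\Gamma_\ell$. We apply Theorem~\ref{main} over this extension. For each of the finitely many remaining primes, $\rho_\ell$ is Hodge--Tate, so $\Gamma_\ell$ is open in $\bG_\ell(\Q_\ell)$ by \cite{Bog}. As $w$ is a cocharacter of $\bG_\ell$, the group $w^{-1}(\Gamma_\ell)$ contains an open subgroup of $\Z_\ell^\times$.
\end{proof}

Theorem~\ref{main} also limits the cyclotomic fields which cohomology of weight $0$ can generate.

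\begin{cor}
\label{cyclotomic}
Suppose $\dim X>0$, and let $K_\ell/K$ be the extension cut out by $\bigoplus_jV_\ell^{2j}(j)$. The degree of $K_\ell\cap\Q(\mu_{\ell^\infty})$ over $\Q$ divides $120$ for all sufficiently large $\ell$, and it is at most $2$ for a set of primes of density $1$.
\end{cor}

\begin{proof}
An ample class gives a copy of $\Q_\ell(-1)$ in $V_\ell^2$. So if $\rho_\ell(\sigma)=w(a)$, the cyclotomic character takes the value $a^{-2}$ at $\sigma$, and $\sigma$ acts trivially on each $V_\ell^{2j}(j)$. Now apply parts (ii) and (i) of Theorem~\ref{main}.
\end{proof}

Degree $2$ does occur. If $X$ is the square of an elliptic curve without complex multiplication and $\ell$ is large, then $\Gal(K_\ell/K)\cong\PGL_2(\Z_\ell)$, and the determinant modulo squares cuts out the quadratic subfield of $\Q(\mu_\ell)$.

\begin{remark}
The cohomology of $X$ is expected to be semisimple. For the roots of unity in $\Z_\ell^\times$, with $\ell$ odd, semisimplification makes no difference to our results. Indeed, the first paragraph of the proof of Proposition~\ref{lift} applies equally to the image of $\Gal_K$ acting on $H^*(\bar X,\Q_\ell)$.
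\end{remark}

Finally, the results do not require the system to come from a variety. Call a compatible system with coefficients in $\Q$ \emph{pure of weight} $i\in\Z$ if, for almost all $v$, the complex roots of the characteristic polynomial of $\Fr_v$ have absolute value $|O_K/v|^{i/2}$. A finite direct sum of pure systems has a weight cocharacter $w$, defined as before.

\begin{thm}
Let $\{\rho_\ell\}$ be a finite direct sum of pure semisimple compatible systems of $K$. Suppose that each $\rho_\ell$ is Hodge--Tate at the places above $\ell$, and that conditions (a) and (b) of Theorem~\ref{envelope} hold. Then the conclusions of Theorem~\ref{main} and Corollary~\ref{squares} hold for $\{\rho_\ell\}$.
\end{thm}

\begin{proof}
The geometric origin of the system was used at three points. The Hodge--Tate property was used in Lemma~\ref{abelian}, conditions (a) and (b) were used to apply Theorem~\ref{envelope}, and purity was used to define $w$ on $\bT_v$ and prove (\ref{key}). All three are now hypotheses.
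\end{proof}

\end{document}
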